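\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textnormal{(\roman*)}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\ind}{\!\uparrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\title[$Q$-polynomial schemes of primitive groups]{$Q$-polynomial association schemes of primitive permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

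\begin{document}
\begin{abstract}
Let $G$ be a finite primitive permutation group whose orbitals form a symmetric association scheme with $d$ classes. For $d$ larger than an absolute constant, we classify the schemes of this kind which are $Q$-polynomial. We also deduce that such a scheme is $Q$-polynomial if and only if it is $P$-polynomial. This proves, for all Schurian schemes, a conjecture made by Bannai and Ito in 1984.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a transitive permutation group on a finite set $X$. Suppose that its \textit{orbitals} $R_0,R_1,\dots,R_d$, that is, its orbits on $X\times X$, are all symmetric. They form a symmetric association scheme $\X(G)$ with $d$ classes. Schemes arising in this way are called \textit{Schurian}, and $\X(G)$ is primitive precisely when $G$ is. The permutation character of $G$ is multiplicity-free, and the space of real functions on $X$ decomposes as
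\[\R^X=V_0\oplus V_1\oplus\dots\oplus V_d,\]
where the $V_i$ are absolutely irreducible and $V_0$ consists of the constants. For subspaces $U$ and $U'$ of $\R^X$, write $UU'$ for the span of the pointwise products of their elements.

\begin{definition}
The scheme $\X(G)$ is \textit{$P$-polynomial} if the orbitals can be ordered so that $R_i$ consists of the pairs at distance $i$ in the graph $R_1$. It is then called the \textit{distance scheme} of this graph. The scheme is \textit{$Q$-polynomial} if the constituents can be ordered so that $(V_0+V_1)^i=V_0+V_1+\dots+V_i$ for all $i\leq d$.
\end{definition}

The first condition says that $G$ acts distance-transitively on a graph. The second is its algebraic dual. Bannai and Ito \cite[p.~312]{BI84} conjectured that a primitive symmetric scheme with sufficiently many classes is $P$-polynomial if and only if it is $Q$-polynomial; see also \cite[Conjecture~4.2]{MT09}. We prove this for Schurian schemes. Our main result is the following classification.

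\begin{theorem}\label{main}
There is an absolute constant $d_0$ with the following property. A primitive symmetric Schurian scheme with at least $d_0$ classes is $Q$-polynomial if and only if it is the distance scheme of one of these graphs:
\begin{enumerate}
\item a Johnson graph or a folded Johnson graph,
\item a Grassmann graph, a dual polar graph or a half dual polar graph,
\item a Hamming graph,
\item a halved cube, a folded cube or a folded halved cube,
\item a bilinear, alternating or Hermitian forms graph,
\item a cycle.
\end{enumerate}
\end{theorem}

The list is arranged by the socle of $G$. The socle is alternating in (i), classical in (ii) and abelian in (iv)--(vi). Family (iii) is the only one in which it can be a product of several non-abelian simple groups.

Most of our arguments for groups of Lie type apply to distance-transitive graphs as well. They show that the same list describes the $P$-polynomial schemes, which gives the equivalence.

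\begin{theorem}\label{BI}
A primitive symmetric Schurian scheme with at least $d_0$ classes is $P$-polynomial if and only if it is $Q$-polynomial.
\end{theorem}

Both theorems depend on the classification of finite simple groups. One of our tools is elementary and needs neither primitivity nor a bound on $d$, so we state it here. A \textit{suborbit at $x$} is an orbit $R_j(x)$ of the stabiliser $G_x$.

\begin{proposition}\label{two}
Suppose that $\X(G)$ is $Q$-polynomial and let $x\in X$. A non-identity element of $G$ fixes pointwise at most two suborbits at $x$.
\end{proposition}

\subsection{Background}

Our strategy comes from Turek's classification of the multiplicity-free subgroups of symmetric groups \cite{Tur23}, which builds on work of Saxl \cite{Sax81}. It has two steps. First, a multiplicity-free character has degree at most the sum of all the irreducible degrees, and this leaves only a short list of large subgroups. Second, whole families on the list are removed by finding an obstruction in a small configuration and showing that it persists. We use the first step unchanged. In the second, the repeated constituents of \cite{Tur23} are replaced by two other obstructions: characters of Levi subgroups with many Galois conjugates, and elements of small support which fix too many points.

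The classification of primitive distance-transitive graphs has a long history. Praeger, Saxl and Yokoyama \cite{PSY87} reduced it to affine and almost simple groups. The affine case is complete, as is the case of linear groups \cite{ILS86,vBC89}, and the other classical groups of large dimension were studied in the thesis of Inglis \cite{Ing86}. Some groups of Lie type remain; see the survey \cite{vB07} and the recent account in \cite{Hua26}. The implication from $P$ to $Q$ in Theorem~\ref{BI} is close to this body of work, and we quote parts of it.

The main contribution is the opposite implication, for which we know of no comparable programme. Kiyota and Suzuki \cite{KS00} determined the $Q$-polynomial conjugacy class schemes, which form a special case of the diagonal actions considered below. Baddeley \cite{Bad93} analysed multiplicity-free primitive groups by means of the O'Nan--Scott theorem. Suzuki \cite{Suz98} bounded the number of $Q$-polynomial orderings, and Martin and Williford \cite{MW09} deduced a bound on the splitting field, which is essential for us. Our treatment of groups of bounded rank follows the idea of Seitz \cite{Sei74} of testing a permutation character against the principal series.

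\subsection{Outline}

In \S\ref{prelim} we collect general results and prove Proposition~\ref{two}. Almost simple groups are treated in \S\S\ref{bounded}--\ref{alternating}. In \S\ref{nonsimple} we prove a $Q$-polynomial counterpart of the reduction of Praeger, Saxl and Yokoyama. Affine groups are handled by duality in \S\ref{final}, where the main theorems are proved.

\section{Preliminaries}\label{prelim}

Throughout, the orbitals of $G$ are symmetric, $H=G_x$ is a point stabiliser and $\pi=1_H\ind^G$. We call $G$ \textit{polynomial} if it is primitive and $\X(G)$ is $P$-polynomial or $Q$-polynomial. We refer to these alternatives as the \textit{$P$-case} and the \textit{$Q$-case}. Unless stated otherwise, `bounded' means bounded by an absolute constant. Logarithms are to base $2$. We write $\mathrm{k}(G)$ for the number of conjugacy classes of $G$, $\mathrm{p}(n)$ for the number of partitions of $n$, and $\phi$ for Euler's function, which satisfies $\phi(e)\geq\sqrt{e/2}$.

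\subsection{Products of constituents}

Give $\R^X$ the inner product $\langle f,f'\rangle=|X|^{-1}\sum_y f(y)f'(y)$, and let $E_i$ be the orthogonal projection onto $V_i$. If $f_1,\dots,f_m$ is an orthonormal basis of $V_i$, the \textit{spherical function} of $V_i$ is
\begin{equation}\label{spherical}
\omega_i(y,z)=\frac1m\sum_{a=1}^m f_a(y)f_a(z).
\end{equation}
It is constant on orbitals and equals $1$ on the diagonal. The function $\omega_i(x,\cdot)$ spans the $H$-invariants of $V_i$.

In this subsection $\X(G)$ is $Q$-polynomial. We use the following standard facts \cite{BI84,BCN89}. With $V_i=0$ for $i>d$, we have
\[V_{i+1}\subseteq V_1V_i\qquad\text{and}\qquad V_iV_j\subseteq V_{|i-j|}+\dots+V_{i+j}.\]
Moreover, $\omega_i$ is a polynomial of degree $i$ in $\omega_1$. Put $\psi=1-\omega_1$ and let $\psi_j$ be its value on $R_j$, where $R_0$ is the diagonal. The numbers $\psi_j$ are pairwise distinct, with $\psi_0=0$ and $\psi_j>0$ for $j>0$. In particular, $G$ is faithful on $V_1$, so $\dim V_1\geq3$ if $G$ is not soluble.

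\begin{lemma}\label{displacement}
\leavevmode
\begin{enumerate}
\item For $g\in G$, the function $D_g(y)=\psi(y,gy)$ lies in $V_0+V_1+V_2$.
\item For $F\in V_0+V_1+V_2$ there is a polynomial $P$ of degree at most $2$ such that the mean of $F$ over $R_j(x)$ is $P(\psi_j)$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{spherical}, $1-D_g$ lies in $V_1V_1$, which gives (i). The average of the $H$-translates of $F$ is a linear combination of the functions $\omega_i(x,\cdot)$ with $i\leq2$, which gives (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{two}]
If $g$ fixes three suborbits pointwise, the polynomial attached to $D_g$ has three roots, so it is zero. Since $D_g\geq0$, we get $D_g=0$ and hence $g=1$.
\end{proof}

The next lemma is a non-vanishing statement for Krein parameters, of the kind studied in \cite{Suz98}.

\begin{lemma}\label{square}
If $\dim V_1\geq3$ and $1\leq a\leq d-1$, then $V_aV_a$ contains $V_1$ or $V_2$.
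\end{lemma}

\begin{proof}
Suppose not. Then $V_aV_a$ is orthogonal to $V_1+V_2$. For $f,f'\in V_1$ and $u,u'\in V_a$ this gives $\langle fu,u'\rangle=0$ and $\langle f'fu,u'\rangle=\langle f,f'\rangle\langle u,u'\rangle$. Thus
\[E_a(fu)=0\qquad\text{and}\qquad E_a(f'fu)=\langle f,f'\rangle u.\]
For any $w\in V_{a-1}$ we also have $E_{a+1}(f'fw)=E_{a+1}(f'E_a(fw))$.

Let $f_1,f_2,f_3\in V_1$ be orthonormal and let $w\in V_{a-1}$. Put $u_i=E_a(f_iw)$ and $w'=f_1u_2-f_2u_1$. The identities above show that $w'\in V_{a-1}$, that $E_a(f_1w')=u_2$ and that $E_a(f_3w')=0$. Therefore
\[E_{a+1}(f_3f_2w)=E_{a+1}(f_3u_2)=E_{a+1}(f_1f_3w')=0.\]
Products of orthogonal pairs in $V_1$, together with the constants, span $V_1V_1$. Hence $V_1V_1V_{a-1}$ is orthogonal to $V_{a+1}$, a contradiction.
\end{proof}

\begin{theorem}[{\cite{MW09}}]\label{field}
If $\dim V_1\geq3$, the values of the spherical functions generate a field of degree at most $2$ over $\mathbb{Q}$.
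\end{theorem}

The character of $V_i$ takes $g$ to the trace of $gE_i$. So in this situation each constituent of $\pi$ has at most two Galois conjugates.

\subsection{Distance-transitive graphs}

The distance schemes of all the graphs in Theorem~\ref{main} are $Q$-polynomial \cite[Chapters~8 and~9]{BCN89}. We also quote the following results.

\begin{theorem}\label{DT}
Let $G$ act primitively and distance-transitively on a graph $\Gamma$ with vertex set $X$, valency at least $3$ and diameter $d\geq3$.
\begin{enumerate}
\item We have $d\leq5\log|X|$ \textnormal{\cite{Pyb99}}.
\item Either $\Gamma$ is a Hamming graph, or $G$ is affine or almost simple \textnormal{\cite{PSY87}}.
\item If $G$ is affine, then $d$ is bounded or $\Gamma$ is as in Theorem~\textnormal{\ref{main}(iii)--(v)}; see \textnormal{\cite{vB07}}.
\item If $G$ has socle $\mathrm{PSL}_n(q)$ with $n\geq8$, then $\Gamma$ is a Grassmann graph \textnormal{\cite{ILS86,vBC89}}.
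\end{enumerate}
\end{theorem}

\subsection{Orders and Galois conjugates}

The following is the bound of \cite{Sax81,Tur23}, in a form valid for any group.

\begin{lemma}\label{order}
We have $|H|\geq\sqrt{|G|/\mathrm{k}(G)}$.
\end{lemma}

\begin{proof}
As $\pi$ is multiplicity-free, $|G:H|\leq\sum_{\chi\in\Irr(G)}\chi(1)\leq\sqrt{\mathrm{k}(G)|G|}$.
\end{proof}

\begin{definition}
Let $S$ be a non-abelian simple group and $L\leq S$. For $\zeta\in\Irr(S)$, count the orbits of $\Aut(S)$ on $\Irr(S)$ which contain a Galois conjugate of $\zeta$. Let $\gamma(S,L)$ be the maximum of this number over the constituents $\zeta$ of $1_L\ind^S$.
\end{definition}

Note that $\gamma(S,L')\geq\gamma(S,L)$ whenever $L'\leq L$.

\begin{lemma}\label{gamma}
Let $G$ be polynomial and almost simple with socle $S$, and put $L=H\cap S$. Then $\gamma(S,L)\leq2$ in the $Q$-case, and $\gamma(S,L)\leq d\leq5\log|S|$ in the $P$-case. All multiplicities in $1_L\ind^S$ are at most $|\Out(S)|$.
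\end{lemma}

\begin{proof}
A constituent $\zeta$ of $1_L\ind^S$ lies under a constituent $\chi$ of $\pi$, and a Galois conjugate $\zeta^\sigma$ lies under the constituent $\chi^\sigma$. The characters of $S$ under a given constituent form one $G$-orbit. The bounds on $\gamma$ now follow from Theorems~\ref{field} and~\ref{DT}(i). The multiplicity of $\zeta$ is $\langle\pi,\zeta\ind^G\rangle$, which is at most $|G:S|$ because $\pi$ is multiplicity-free.
\end{proof}

To bound $\gamma$ from below we use Harish-Chandra theory \cite[Chapter~9]{Car85}. Two characters parabolically induced from irreducible cuspidal characters of Levi subgroups have a common constituent only if the two cuspidal pairs are conjugate.

\section{Groups of Lie type of bounded rank}\label{bounded}

Fix $r$. In this section $S$ is a simple group of Lie type of untwisted rank at most $r$, with field parameter $q=p^f$ and Weyl group $W$. Asymptotic notation refers to $q\to\infty$ with $r$ fixed. In particular, $|\Out(S)|=O(\log q)$.

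Let $B=UT$ be a Borel subgroup, with $U=O_p(B)$, and let $U_\alpha$ run over the simple root subgroups. We need two standard facts, both valid for large $q$.

First, $U/\Phi(U)=\prod_\alpha U_\alpha/\Phi(U_\alpha)$; see \cite[Lemma~7]{How74}. Each factor is the additive group of a field $F_\alpha$ of order at least $q$, and $T$ acts on the product as a subgroup of index $O(1)$ in $\prod_\alpha F_\alpha^\times$.

Second, let $S_1$ be a simple group of type $\mathrm{PSL}_2$, $\mathrm{PSU}_3$, ${}^2B_2$ or ${}^2G_2$, with Borel subgroup $B_1$. A proper subgroup of $S_1$ which lies in no Borel subgroup has order $O(|B_1|^{4/5})$. This is read off from the lists of maximal subgroups in \cite[Chapter~8]{BHR13}.

\begin{proposition}\label{Borel}
Let $L\leq S$ satisfy $\gamma(S,L)\leq5\log|S|$, and let $q$ be sufficiently large in terms of $r$.
\begin{enumerate}
\item For every Borel subgroup $B=UT$ we have $|B:(L\cap B)U|=q^{o(1)}$. In particular, $L\neq1$.
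\item If all multiplicities in $1_L\ind^S$ are at most $|\Out(S)|$, then $L$ contains a Sylow $p$-subgroup of $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\theta$ be a linear character of $B$ which is trivial on $(L\cap B)U$, and let $e$ be its order. By Mackey's formula, $\theta\ind^S$ and $1_L\ind^S$ have a common constituent $\zeta$. Then $\zeta^\sigma$ is a constituent of $\theta^\sigma\ind^S$. An orbit of $\Aut(S)$ on $\Irr(S)$ meets the principal series of at most $|W||\Out(S)|$ characters of $B/U$. Hence
\[\phi(e)\leq\gamma(S,L)|W||\Out(S)|=O(\log^2q).\]
So the abelian group $B/(L\cap B)U$ has exponent $O(\log^4q)$. It is generated by $r$ elements, and (i) follows.

(ii) The number of orbits of $L$ on $S/B$ is
\[\langle1_L\ind^S,1_B\ind^S\rangle\leq|W||\Out(S)|=q^{o(1)}.\]
Choose $B$ so that $L\cap U$ is a Sylow $p$-subgroup of $L$. Choose $T$ so that $T_0=L\cap T$ is a complement to $L\cap U$ in $L\cap B$. By (i), $|T:T_0|=q^{o(1)}$.

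Let $P>B$ be the minimal parabolic subgroup belonging to $\alpha$. The group induced by $P$ on $\Delta=P/B$ has a normal subgroup $S_1$ of index at most $3$, of one of the four types above. Let $K$ be the intersection of $S_1$ with the image of $L\cap P$. An element of $L$ which maps one point of $\Delta$ to another lies in $P$. Thus $K$ has $q^{o(1)}$ orbits on $\Delta$. Applying (i) to the stabiliser of a point in a longest orbit gives $|K|\geq|B_1|q^{-o(1)}$.

By the second fact, either $K=S_1$ or $K$ has index $q^{o(1)}$ in a Borel subgroup of $S_1$. In both cases $|K|_p\geq|U_\alpha|q^{-o(1)}$. As $L\cap U$ is a Sylow $p$-subgroup of $L\cap P$, its image in $U/O_p(P)\cong U_\alpha$ has index $q^{o(1)}$. Therefore $L\cap U$ has non-zero image in $F_\alpha$.

The group $T_0$ acts as a subgroup of index $q^{o(1)}$ in $\prod_\alpha F_\alpha^\times$. Its image in $F_\alpha^\times$ lies in no proper subfield, and its kernels on the various $F_\alpha$ are distinct. So the $F_\alpha$ are irreducible and pairwise non-isomorphic $\mathbb{F}_pT_0$-modules. The image of $L\cap U$ in $U/\Phi(U)$ is a submodule with non-zero projection to each of them. It is therefore all of $U/\Phi(U)$, and $U\leq L$.
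\end{proof}

\begin{corollary}\label{cor bounded}
If $G$ is polynomial with socle $S$, then $d$ is bounded in terms of $r$.
\end{corollary}

\begin{proof}
We may assume that $q$ is large. By Lemma~\ref{gamma} and Proposition~\ref{Borel}, the proper subgroup $L=H\cap S$ contains a Sylow $p$-subgroup. By Tits' lemma it lies in a proper parabolic subgroup, so $O_p(L)\neq1$. The Borel--Tits theorem then gives a proper parabolic subgroup containing $L$ and normalised by $H$. (See \cite[Theorems~2.6.7 and~3.1.3]{GLS98} for these two results.) By maximality of $H$ it equals $L$. Hence $d+1\leq|W|$.
\end{proof}

\section{Classical groups of large dimension}\label{classical}

Let $M$ be an $n$-dimensional space over a field $F$ of order $q=p^f$, with $n$ larger than a suitable absolute constant. Let $\Omega$ be one of $\SL(M)$, $\mathrm{SU}(M)$, $\mathrm{Sp}(M)$ and $\Omega(M)$, and put $S=\Omega/Z(\Omega)$. With this convention $q$ is a square in the unitary case. Orthogonal groups of odd dimension in characteristic $2$ are regarded as symplectic. In the linear case every subspace counts as totally singular.

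Every automorphism of $S$ is induced by a semilinear map normalising $\Omega$, composed in the linear case with at most one duality. We identify subgroups of $S$ with their preimages in $\Omega$.

\subsection{Large subgroups}

\begin{lemma}\label{large}
If $G$ is primitive with socle $S$, then $L=H\cap S$ is of one of the following kinds.
\begin{enumerate}[label=\textnormal{(\Alph*)}]
\item $L$ is the stabiliser of a totally singular subspace or, in the linear case, of a flag $U<W$ with $\dim U+\dim W=n$.
\item $L$ is the stabiliser of an unordered decomposition $M=U\oplus W$ with $k=\dim U\leq n/2$. Outside the linear case, either $W=U^\perp$ or both subspaces are totally singular.
\item $L$ normalises a quadratic extension field $F'$ of $F$ in $\mathrm{End}(M)$. The form on $M$, if any, comes from a non-degenerate form over $F'$.
\item $L$ preserves up to scalars an $F_0$-structure $M_0$ of $M$, where $|F:F_0|=2$. The form on $M$, if any, comes from a non-degenerate form on $M_0$.
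\item $S$ is linear and $L$ preserves a non-degenerate alternating, symmetric or Hermitian form up to scalars.
\item $q$ is even, and $L$ is the stabiliser of a non-singular point in the orthogonal case, or of a quadratic form in the symplectic case.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|S|\geq q^{n^2/2-O(n)}$, while $\mathrm{k}(G)\leq|\Out(S)|\mathrm{k}(S)\leq q^{O(n)}$ by \cite{LP97}. So Lemma~\ref{order} gives $|L|\geq|S|^{1/2-o(1)}$ as $n\to\infty$, uniformly in $q$.

By Aschbacher's theorem and \cite{Lie85}, either $|H|\leq\max(q^{3n},(n+2)!)$ or $H$ belongs to one of the geometric classes $\mathcal{C}_1,\dots,\mathcal{C}_8$ of \cite[Chapter~4]{KL90}. The first alternative is too small. Members of $\mathcal{C}_4$, $\mathcal{C}_6$ and $\mathcal{C}_7$ have order at most $|S|^{1/4+o(1)}$. Members of $\mathcal{C}_2$ with at least three summands, and members of $\mathcal{C}_3$ and $\mathcal{C}_5$ of degree at least three, have order at most $|S|^{1/3+o(1)}$. The remaining subgroups are those listed.
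\end{proof}

We put $k=\lfloor n/2\rfloor$ in cases (C)--(E) and $k=1$ in case (F).

\subsection{Non-parabolic subgroups}

\begin{proposition}\label{irrational}
There is an absolute constant $c>0$ such that $\gamma(S,L)\geq cq^{ck}$ for every subgroup $L$ of one of the kinds \textnormal{(B)--(F)}.
\end{proposition}

\begin{proof}
Suppose first that $k\geq15$, and put $j=\lfloor k/5\rfloor$. In cases (B), (C) and (D), let $J$ be, respectively, the projection onto $U$, a generator of $F'$ over $F$, and the semilinear involution fixing $M_0$. For each $g\in L$ we have $gJg^{-1}=aJ+b$ with $a\in F^\times$ and $b\in F$. There is a $j$-dimensional subspace $A$ such that $E=A\oplus JA$ is totally singular of dimension $2j$:
\begin{itemize}
\item In (B), take totally singular $j$-subspaces of $U$ and $W$, perpendicular to each other if there is a form. Let $A$ be the graph of an isomorphism between them.
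\item In (C), let $A$ be the $F$-span of a basis of a totally singular $j$-dimensional $F'$-subspace.
\item In (D), take a basis $a_1,b_1,\dots,a_j,b_j$ of a totally singular subspace of $M_0$ and some $t\in F\setminus F_0$. Let $A$ be spanned by the vectors $a_i+tb_i$.
\end{itemize}
These choices are possible because a non-degenerate space of dimension $s$ has Witt index at least $s/2-1$. Use the flag $A<E$ and put $A'=E/A$. In case (E), let $A$ be a totally isotropic $j$-subspace for the form preserved by $L$, use the flag $A<A^\perp$ and put $A'=M/A^\perp$.

Refine the flag as far as possible without subdividing the sections $A$ and $A'$, and let $P$ be its stabiliser in $\Omega$. A Levi subgroup $K$ of $P$ has $O^{p'}(K)\cong\SL_j(q)\times\SL_j(q)$. The map $J$ identifies $A'$ semilinearly with $A$; in case (E) the form identifies $A'$ semilinearly with the dual of $A$. The group $L\cap P$ respects this identification up to scalars. Hence its image in $\PGL(A)\times\PGL(A')$ lies in the graph of an isomorphism $\iota:\PGL(A)\to\PGL(A')$.

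Let $\rho$ be the cuspidal character of $\PGL_j(q)$ attached to a faithful character of $\mathbb{F}_{q^j}^\times/\mathbb{F}_q^\times$, a cyclic group of order $e=(q^j-1)/(q-1)$. The representation $\rho\boxtimes(\bar\rho\circ\iota^{-1})$ of $P$ has a non-zero vector fixed by $L\cap P$, and its constituents on $K$ are cuspidal. By Mackey's formula, $1_L\ind^\Omega$ has a constituent $\zeta$ in the Harish-Chandra series of one of them, say $\delta$.

Suppose that Galois conjugates $\zeta^\sigma$ and $\zeta^\tau$ lie in the same $\Aut(S)$-orbit. Then an automorphism of $K$ takes $\delta^\sigma$ to $\delta^\tau$. It permutes the two quasisimple factors $\SL_j(q)$, and $\bar\rho$ is the image of $\rho$ under the inverse transpose. So the restrictions of $\rho^\sigma$ and $\rho^\tau$ to $\SL_j(q)$ are conjugate under the group of field and graph automorphisms, which has order $2f$. Now $\rho$ has $\phi(e)/j$ Galois conjugates, and at most $j$ of them have the same restriction. Therefore
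\[\gamma(S,L)\geq\frac{\phi(e)}{2fj^2}\geq\frac{q^{k/20}}{3fk^2},\]
which is a bound of the required form.

Now suppose that $k\leq14$. For a maximal totally singular flag $\langle e_1\rangle<\langle e_1,e_2\rangle<\cdots$ with stabiliser $B$, let $\varepsilon_i:B\to F^\times$ give the action on the $i$th section. We choose the flag and a homomorphism $\eta:B\to F^\times$ which is trivial on $L\cap B$ as follows.
\begin{itemize}
\item In (B) with $S$ linear, take non-zero $u\in U$ and $w\in W$. Put $e_1=u+w$, $e_2=u$ and $\eta=\varepsilon_1\varepsilon_2^{-1}$.
\item In (B) with $S$ symplectic, take hyperbolic pairs $u,u'\in U$ and $w,w'\in W$. Put $e_1=u+w$, $e_2=u'-w'$ and $\eta=\varepsilon_1\varepsilon_2$.
\item In (B) with $S$ orthogonal or unitary, take a singular vector $e_1=u+w$ with $u\in U$ non-singular and $w\in W$. Put $\eta=\varepsilon_1^2$ or $\eta=\varepsilon_1^{\sqrt q+1}$, respectively.
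\item In (F), take $e_1$ not perpendicular to the fixed point, or not a zero of the fixed quadratic form. Put $\eta=\varepsilon_1$.
\end{itemize}
Let $\delta$ be the composite of $\eta$ with a faithful character of $F^\times$. As before, $1_L\ind^\Omega$ has a constituent $\zeta$ in the principal series of $\delta$.

Let $t$ generate $F^\times$. In a Cartan subgroup $T\leq B$, take the element $h$ with eigenvalues $t$ on $e_1$ and $t^{-1}$ on $e_3$, the forced eigenvalues on their hyperbolic partners, and all other eigenvalues $1$. The order $e$ of $\delta(h)$ is at least $\sqrt q-1$. An automorphism of $\Omega$ normalising $T$ takes $h$ to an element with eigenvalues in $\{1\}\cup\{t^{\pm p^i}:0\leq i<f\}$. So $\delta^\sigma(h)$ takes at most $(2f+1)^2$ values while $\zeta^\sigma$ stays in one $\Aut(S)$-orbit. Thus $\gamma(S,L)\geq\phi(e)/(2f+1)^2$, which again suffices.
\end{proof}

When $k$ is small compared with $n$, the scheme can be seen inside a subspace of dimension $O(k)$.

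\begin{lemma}\label{shrink}
Let $G$ be polynomial, with $L$ of kind \textnormal{(B)} or \textnormal{(F)} and $n\geq20k$. Then $d$ is bounded in terms of $q$ and $k$. In the $P$-case with $S$ not linear, $d\leq30k^2\log q$.
\end{lemma}

\begin{proof}
Suppose that $S$ is linear. Given two points $(U,W)$ and $(U',W')$ of $X$, we can write $M=M_1\oplus M_2$ with $\dim M_1=4k$, $U+U'\leq M_1$ and $M_2\leq W\cap W'$. The group $\Omega$ is transitive on decompositions with these dimensions, so the first assertion follows.

Suppose that $S$ is symplectic and $L$ fixes a quadratic form $\kappa$. The points of $X$ are the forms $\kappa_u=\kappa+(\cdot,u)^2$ with $\kappa(u)\in\{t^2+t:t\in F\}$. By Witt's theorem, for $u\neq w$ the $S$-orbital of $(\kappa_u,\kappa_w)$ is determined by
\[\kappa_u(u+w)=\kappa(u)+\kappa(w)+(u,w)+(u,w)^2.\]
Hence $d\leq q$. Given $w\neq0$ with $\kappa(w)=t^2+t$, we can choose $u\notin\langle w\rangle$ with $(u,w)=t$ and any prescribed value of $\kappa(u)$. So every non-diagonal orbital graph has diameter at most $2$, and $d\leq2$ in the $P$-case.

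In the remaining cases $X$ is an orbit of $k$-subspaces. Fix a hyperbolic subspace $M_1$ of dimension $6k$. Let $G_1$ be its stabiliser in $G$, and let $X_1$ be the set of members of $X$ contained in $M_1$. Any isometry of $M$ can be corrected on $M_1^\perp$ so that it lies in $\Omega$.

A space of dimension at most $3k$, with a possibly degenerate form of the relevant kind, embeds isometrically in $M_1$. By Witt's theorem, every triple of points of $X$ is therefore $S$-conjugate to a triple in $X_1$. Next suppose that $g\in G$ maps $U,U'\in X_1$ into $X_1$. The hyperbolic spaces $gM_1$ and $M_1$ both contain $gU+gU'$. By Witt's theorem, some element of $\Omega$ maps $gM_1$ to $M_1$ and fixes $gU+gU'$ pointwise. So two pairs in $X_1$ which are $G$-conjugate are $G_1$-conjugate.

It follows that the orbitals of $G_1$ on $X_1$ are the restrictions of $R_0,\dots,R_d$, and that the same triangles of orbitals occur in $X_1$ as in $X$. In particular, $d<|X_1|\leq q^{6k^2}$. In the $P$-case the graph induced on $X_1$ is distance-transitive of diameter $d$. It is not a cycle, since a quasisimple group acts non-trivially on it. The bound of \cite{Pyb99} holds for every distance-regular graph of valency at least $3$, so $d\leq5\log|X_1|\leq30k^2\log q$.
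\end{proof}

\subsection{Parabolic subgroups}

\begin{lemma}\label{flags}
Let $S$ be linear and let $X$ be the set of flags $U<W$ of dimensions $k$ and $n-k$, where $4\leq k<n/2$. Then $\X(G)$ is not $Q$-polynomial.
\end{lemma}

\begin{proof}
Suppose that it is, and let $x=(U,W)$. For $0\leq s\leq k$, consider the flags $y=(U',W')$ for which
\[U\cap W'=U'\cap W=U\cap U'\qquad\text{and}\qquad U+W'=U'+W=W+W',\]
with these spaces of dimensions $k-s$ and $n-k+s$. The conditions are self-dual and define a single suborbit at $x$. Number the orbitals so that it is $R_s(x)$, and put $z_s=1-q^{-s}$.

For a vector $u$ and a functional $\lambda$ with $\lambda(u)=0$, consider the element $g:v\mapsto v+\lambda(v)u$. Let $F_1$ be the mean of $D_g$, where $u\in U$ is chosen uniformly and then $\lambda$ is chosen uniformly subject to $\lambda(u)=0$. Let $F_2$ be the mean over $u\in U$ and all $\lambda$ vanishing on $W$.

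Let $y\in R_s(x)$. If $u\in U'$, then $g$ fixes $y$. Otherwise $u\notin W'$, and this happens with probability $z_s$. As $\Omega$ is transitive on the triples $(u,U',W')$ with $u\notin W'$, we get $F_1(y)=\beta z_s$ for some $\beta>0$ independent of $s$.

Dually, if $\lambda$ vanishes on $W$, then either it vanishes on $W'$ and $g$ fixes $y$, or it does not vanish on $U'$. The latter has probability $z_s$. When $u\notin W'$ and $\lambda(U')\neq0$, the pair $(y,gy)$ lies in $R_1$. Hence $F_2(y)=\psi_1z_s^2$.

Let $P_1$ and $P_2$ be the polynomials attached to $F_1$ and $F_2$ by Lemma~\ref{displacement}. The equality $\beta^2P_2=\psi_1P_1^2$ holds at the five points $\psi_0,\dots,\psi_4$, so it holds identically. Thus $P_1$ is linear with root $0$, and $P_2$ has no non-zero root. However, $F_2$ vanishes at every flag with $U'=U$ or $W'=W$, and these flags include a suborbit other than $\{x\}$. This is a contradiction.
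\end{proof}

For the next two lemmas, $S$ is not linear, $m$ is the Witt index of $M$, and $X$ is the set of totally singular $k$-subspaces with $3\leq k<m$. A pair $(U,U')$ has \textit{type} $(i,j)$ if $\dim(U\cap U')=k-i$ and $\dim(U^\perp\cap U')=k-j$. The types which occur are those with $0\leq j\leq i\leq k$ and $i-j\leq m-k$. By the Bruhat decomposition each type is an orbital of $S$, except that for orthogonal groups of plus type each type with $i-j=m-k$ splits into two orbitals. These are distinguished by the family of the maximal totally singular subspace $U+(U^\perp\cap U')$.

\begin{lemma}\label{polarQ}
The scheme $\X(G)$ is not $Q$-polynomial.
\end{lemma}

\begin{proof}
Suppose that it is, and let $x=U$. If $S$ is orthogonal, take independent $a,b\in U$ and let $g\in\Omega$ be the map $v\mapsto v+(v,a)b-(v,b)a$. It fixes $U^\perp$ pointwise, so it fixes all $U'$ of types $(0,0)$ and $(1,0)$. If $U'$ has type $(1,1)$ and $v\in U'\setminus U$, then $gv-v\in U\cap v^\perp=U\cap U'$. So $g$ fixes these subspaces too, contrary to Proposition~\ref{two}.

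Let $S$ be symplectic or unitary, and let $g$ be a transvection along a singular vector $h$. If $h\perp U'$, then $g$ fixes $U'$, and otherwise $(U',gU')$ has type $(1,1)$. By Lemma~\ref{displacement}(i), the indicator function of $\{U':h\not\perp U'\}$ lies in $V_0+V_1+V_2$. Let $F_1$ be the mean of these indicator functions over $h\in U$, and let $F_2$ be their mean over the singular vectors $h\in U^\perp\setminus U$. The second set of vectors is a union of cosets of $U$.

If $U'$ has type $(j,j)$, then $U$ maps onto the dual of $U'/(U\cap U')$. So in each coset of $U$ in $U^\perp$ the proportion of vectors perpendicular to $U'$ is $q^{-j}$. Hence the $H$-invariant function $F_1-F_2$ vanishes on the types $(0,0)$, $(1,1)$ and $(2,2)$. By Lemma~\ref{displacement}(ii) it is zero. But $F_1=0<F_2$ on type $(1,0)$, a contradiction.
\end{proof}

\begin{lemma}\label{polarP}
The scheme $\X(G)$ is not $P$-polynomial.
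\end{lemma}

\begin{proof}
We first check that every type other than $(k,0)$ is an orbital of $G$. Only plus type with $k>m/2$ needs attention. There, an element of $G$ which swaps a pair of type $(m-k+1,1)$ also swaps two maximal totally singular subspaces meeting in dimension $m-1$. So $G$ interchanges the two families, and the split orbitals fuse.

Suppose that $\X(G)$ is $P$-polynomial and let $U'\in R_1(U)$. Pairs of distinct members of $R_1(U)$ lie in $R_1\cup R_2$, so they have at most two types. If $(U,U')$ had type $(k,0)$, all complements to $U$ in $U+U'$ would lie in $R_1(U)$, and the types $(1,0)$, $(2,0)$ and $(3,0)$ would occur. So $R_1$ is a whole type.

Use a hyperbolic basis adapted to $U$ and $U'$. As $k<m$, we can write $M=M_1\perp M_2$ with $M_1$ hyperbolic of dimension $4$, so that
\[U=\langle u\rangle\oplus U_2\qquad\text{and}\qquad U'=\langle u'\rangle\oplus U_2',\]
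where $u,u'\in M_1$ are independent and $U_2,U_2'\leq M_2$. Consider the singular points $\langle u''\rangle\neq\langle u\rangle,\langle u'\rangle$ of $M_1$ such that $u''\perp u$ if and only if $u'\perp u$. Some of them are perpendicular to $u'$ and some are not. The subspaces $\langle u''\rangle\oplus U_2'$ lie in $R_1(U)$, so both types $(1,0)$ and $(1,1)$ occur within $R_1(U)$. These types must be $R_1$ and $R_2$ in some order.

Therefore any two members of $R_1(U)\cup\{U\}$ meet in dimension $k-1$. Such a family has a common $(k-1)$-subspace or lies in a $(k+1)$-space. The first is impossible because $L$ is irreducible on $U$. The second is impossible because a pair of type $(1,0)$ spans a totally singular space and a pair of type $(1,1)$ does not.
\end{proof}

\begin{corollary}\label{cor classical}
If $G$ is polynomial with socle $S$, then $d$ is bounded or $\X(G)$ is as in Theorem~\textnormal{\ref{main}(ii)}.
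\end{corollary}

\begin{proof}
By Theorem~\ref{DT}(iv), we may assume in the $P$-case that $S$ is not linear. Apply Lemma~\ref{large}. In case (A), subspaces in the linear case and maximal totally singular subspaces in the other cases give the schemes in Theorem~\ref{main}(ii). For the remaining parabolic actions $d$ is bounded in terms of $k$, and Lemmas~\ref{flags}--\ref{polarP} give $k\leq3$.

In cases (B)--(F) we have $\gamma(S,L)\leq2000k^2\log q$. Indeed, if $n<20k$ this follows from Lemma~\ref{gamma} and $|S|\leq q^{n^2}$, and otherwise it follows from Lemmas~\ref{gamma} and~\ref{shrink}. By Proposition~\ref{irrational}, both $q$ and $k$ are bounded. If $n<20k$, then $|S|$ is bounded. If $n\geq20k$, then Lemma~\ref{shrink} bounds $d$.
\end{proof}

\section{Alternating groups}\label{alternating}

\begin{proposition}\label{prop alternating}
If $G$ is polynomial with socle $A_n$, then $d$ is bounded or $\X(G)$ is as in Theorem~\textnormal{\ref{main}(i)}.
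\end{proposition}

\begin{proof}
We may assume that $n$ is large. Lemma~\ref{order} gives $|H|>4^n$, so $H$ is not primitive on $\{1,\dots,n\}$ by \cite{PS80}. Thus $X$ consists of the subsets of a given size, or of the partitions into $b$ blocks of size $a$. If $a,b\geq3$, the permutation character of $S_n$ is not multiplicity-free \cite[Theorem~1.1]{BBP22}, and so neither is $\pi$. For subsets and for $b=2$, any two points of $X$ are fixed by a transposition. So $A_n$ and $S_n$ have the same orbitals, and we obtain the Johnson and folded Johnson schemes.

It remains to exclude perfect matchings, for which $d+1\geq\mathrm{p}(n/2)$. In the $P$-case this contradicts Theorem~\ref{DT}(i). In the $Q$-case, let $g$ be a $3$-cycle whose support contains no edge of $x$. It changes two edges of a matching $y$ if its support contains an edge of $y$, and three edges otherwise. Each alternative places $(y,gy)$ in a single orbital. So $D_g$ is a non-constant affine function of the number of edges of $y$ in the support of $g$.

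The group $H$ is transitive on the $\binom n2-\frac n2$ pairs which are not edges of $x$. Hence the mean of $D_g$ over a suborbit is a non-constant affine function of the number of edges which its members share with $x$. By Lemma~\ref{displacement}, a non-constant polynomial of degree at most $2$ takes at most $n/2+1$ values at $\psi_0,\dots,\psi_d$. So $\mathrm{p}(n/2)\leq n+2$, which is false for large $n$.
\end{proof}

\section{Groups with a non-simple non-abelian socle}\label{nonsimple}

In this section $G$ is primitive, $\X(G)$ is $Q$-polynomial with $d\geq4$, and the socle of $G$ is $N=T_1\times\dots\times T_k$. Here $k\geq2$ and each $T_i$ is isomorphic to a non-abelian simple group $T$. By the O'Nan--Scott theorem \cite{LPS88}, one of the following holds.
\begin{itemize}
\item \textit{Twisted wreath type}: $N_x=1$, the group $H$ embeds in $S_k$, and $T$ is a section of $H$.
\item \textit{Diagonal type}: $N_x\cong T$ is a diagonal subgroup and $|G:N|\leq k!\,|\Out(T)|$.
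\item \textit{Product type}: $X=Y^\ell$ with $\ell\geq2$, $G\leq K\wr S_\ell$ and $N=Z^\ell$. Here $K$ is an almost simple or diagonal primitive group on $Y$ with socle $Z$.
\end{itemize}

\subsection{Supports}

Regard $\R^X$ as the space of functions on $N$ which are constant on left cosets of $N_x$. For $I\subseteq\{1,\dots,k\}$, let $W_I$ be the space of functions on $N$ which depend only on the coordinates in $I$ and have mean zero in each of them. Every $N$-submodule of $\R^N$ is the direct sum of its intersections with the spaces $W_I$. We call $I$ a \textit{support} of the submodule if this intersection is non-zero. The supports of $W_IW_{I'}$ contain the symmetric difference of $I$ and $I'$ and lie in $I\cup I'$.

By Clifford's theorem, the supports of $V_a$ form one $G$-orbit; let $s_a$ be their size. The irreducible characters of $N$ occurring in $V_a$ all have the same degree. On the other hand, the non-trivial irreducible characters of $T$ do not all have the same degree, since this degree would divide both $|T|$ and $|T|-1$.

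\begin{lemma}\label{union}
If $U\subseteq W_I$ and $U'\subseteq W_{I'}$ are non-zero $N$-submodules, then $I\cup I'$ is a support of $UU'$.
\end{lemma}

\begin{proof}
Take non-zero $f\in U$ and $f'\in U'$, and let $r_t$ denote right translation by $t\in N$. For $g\in N$ put $F_g=f\cdot(gf')$. The component of $F_g$ in $W_{I\cup I'}$ is its image under the orthogonal projection
\[\Pi=\prod_{i\in I\cap I'}\Big(1-\frac1{|T|}\sum_{t\in T_i}r_t\Big).\]
The mean of $\langle F_g,r_tF_g\rangle$ over $g\in N$ is $\langle f,r_tf\rangle\langle f',r_tf'\rangle$, and the second factor equals $\langle f',r_t^{-1}f'\rangle$. So the mean of $\|\Pi F_g\|^2$ is
\[\Big\langle f\otimes f',\prod_{i\in I\cap I'}(1-B_i)(f\otimes f')\Big\rangle,\qquad\text{where } B_i=\frac1{|T|}\sum_{t\in T_i}r_t\otimes r_t^{-1}.\]
The $B_i$ are commuting symmetric operators on $W_I\otimes W_{I'}$, and each is a mean of orthogonal operators. A vector fixed by $B_i$ is therefore fixed by all $r_t\otimes r_t^{-1}$ with $t\in T_i$. The pairs $(t,t^{-1})$ generate $T_i\times T_i$, since they generate a subdirect subgroup and inversion is not an automorphism. So such a vector is zero. Hence each $1-B_i$ is positive definite, and $\Pi F_g\neq0$ for some $g$.
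\end{proof}

\begin{lemma}\label{Hamming}
Let $a\geq1$. Suppose that $s_a<k$ and that $V_aV_a\subseteq V_0+V_a+V_b$ for some $b$. Then $N_x=C_1\times\dots\times C_k$ with $1\neq C_i<T_i$, and $\omega_a$ is a non-constant affine function of the Hamming distance on $X=\prod_iT_i/C_i$.
\end{lemma}

\begin{proof}
By primitivity, $V_0+V_a$ generates the algebra $\R^X$. So the supports of $V_a$ cover $\{1,\dots,k\}$, and there are at least two of them. By Lemma~\ref{union}, $s_b>s_a$.

For a support $I$ of $V_a$, put $U_I=V_a\cap W_I$ and $T_I=\prod_{i\in I}T_i$. All supports of $U_IU_I$ lie in $I$, so $V_0+U_I$ is an algebra. Being invariant under left translations, it is the algebra of all functions on $T_I/C$ for some proper subgroup $C$.

Suppose that $|I|\geq2$. For $i\in I$ this algebra has no non-constant $T_i$-invariant, so $T_iC=T_I$. If $|I|\geq3$, then $C$ projects onto every pair of factors, which forces $C=T_I$. If $|I|=2$, then $C$ is a diagonal subgroup. In this case $U_I$ has a constituent of degree $\rho(1)^2$ for every non-trivial $\rho\in\Irr(T)$, and these degrees are not all equal. Both cases are impossible, so $s_a=1$.

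Thus $V_a$ is the sum of the spaces of functions of mean zero on sets $T_i/C_i$ of equal size. Comparing degrees again gives $C_i\neq1$. As $V_0+V_a$ generates $\R^X$, we have $N_x=\prod_iC_i$. The formula for $\omega_a$ follows from \eqref{spherical}.
\end{proof}

\subsection{Constituents of full support}

\begin{lemma}\label{product}
If $s_1=k$ and $G$ is of product type, then $d\leq11$.
\end{lemma}

\begin{proof}
Let $W$ be the space of functions of mean zero on $Y$, so that $V_1\subseteq W^{\otimes\ell}$. For $b\in Z$, let $\mu_b:W\otimes W\to W$ send $\kappa$ to the function $y\mapsto\kappa(y,by)$ minus its mean.

We claim that the maps $\mu_b$ have zero common kernel. Suppose that $\kappa(y,by)=c(b)$ for all $y$ and $b$. Then $c(bh)=c(b)$ whenever $h\in Z$ fixes a point. The point stabilisers generate $Z$, so $c$ is constant. Hence $\kappa$ is constant, and so $\kappa=0$, as claimed.

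Take $0\neq f\in V_1$ and $1\leq r\leq\ell$. The function
\[\kappa(y,y')=\sum_{z\in Y^{\ell-r}}f(y,z)f(y',z)\qquad(y,y'\in Y^r)\]
is a non-zero element of $(W\otimes W)^{\otimes r}$. So it is not killed by some $\mu_{b_1}\otimes\dots\otimes\mu_{b_r}$. This says that the product of $f$ with one of its $N$-translates has a non-zero component in $W^{\otimes r}\otimes1$. Call $r$ the \textit{weight} of this component. Each $V_a$ has a single weight, and $V_1+V_2$ involves all of $1,\dots,\ell$. Hence $\ell=2$ and $V_2\subseteq W\otimes1+1\otimes W$.

Let $U_1$ and $U_2$ be spanned by the functions $f(\cdot,z)$ and $f(z,\cdot)$, respectively, for $f\in V_1$ and $z\in Y$. Let $\lambda$ be a functional on $\R^Y$ which vanishes on $\R1+U_1$. Applied in the first variable, $\lambda$ maps $V_0+V_1+V_2$ into the constants. So for $f,f'\in V_1$ the function $\kappa(z,z')=\lambda(f(\cdot,z)f'(\cdot,z'))$ is killed by every $\mu_b$, and is therefore zero. Thus $\R1+U_1$ is an algebra, and so is $\R1+U_2$. The tensor product of these algebras contains $V_0+V_1$, so it is $\R^X$. Hence $U_1=W$.

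After conjugating in $K\wr S_2$, we may replace $K$ by the group induced on $Y$ by the stabiliser in $G$ of a coordinate. Its orbitals are symmetric, so $W$ is a direct sum of distinct absolutely irreducible $K$-modules $W_i$. The constituent $V_1$ lies in one of the $G$-modules $W_i\otimes W_j+W_j\otimes W_i$. So $W=W_i+W_j$, and $K$ has at most three orbitals. The modules $W_i\otimes1+1\otimes W_i$ are irreducible for $G$, so one of them is $V_2$. It follows that $\omega_2$ is invariant under $K\wr S_2$ and takes at most six values. As $\omega_2$ is quadratic in $\psi$, we get $d+1\leq12$.
\end{proof}

\begin{lemma}\label{diagonal}
If $s_1=k$ and $G$ is of twisted wreath or diagonal type, then $|G|$ is bounded.
\end{lemma}

\begin{proof}
For each $\rho\in\Irr(T)$, the restriction of $\pi$ to $N$ contains $\rho\boxtimes1\boxtimes\dots\boxtimes1$ in the first case and $\rho\boxtimes\bar\rho\boxtimes1\boxtimes\dots\boxtimes1$ in the second. Comparing degrees gives at least two indices $a\geq1$ with $s_a\leq2$, and one of them is less than $d$.

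Suppose that $k\geq13$. Lemma~\ref{square} gives $s_2\leq4$, and $V_3\subseteq V_1V_2$ then gives $s_3\geq k-4\geq9$. The supports of $V_2V_2$ have size at most $8$, so $V_2V_2\subseteq V_0+V_2+V_4$. Now Lemma~\ref{Hamming}, with $a=2$, contradicts the form of $N_x$. Hence $k\leq12$. This settles the twisted wreath type, and for the diagonal type it remains to bound $|T|$.

Theorem~\ref{field}, applied to the constituents lying over the characters above, gives $\gamma(T,1)\leq4$. Suppose that $T$ is of Lie type. Proposition~\ref{irrational}, applied to a subgroup of kind (B) with summands of nearly equal dimension, bounds the rank of $T$. Proposition~\ref{Borel}(i) then bounds its field. So we may assume that $T=A_n$ with $n$ large.

If $k\geq3$, then
\[\frac{|T|}{2\cdot12!}\leq\frac{|X|}{|H|}\leq d+1\leq\mathrm{k}(G)\leq2\cdot12!\,(2\mathrm{p}(n))^{12},\]
which bounds $n$.

If $k=2$, identify $X$ with $T$ and $x$ with $1$. Then $H$ acts by automorphisms, possibly composed with inversion, so it preserves cycle types. We have $\omega_1(1,t)=\Theta(t)/\Theta(1)$, where $\Theta$ is a sum of at most four irreducible characters of $T$. Thus $\Theta$ takes distinct values on distinct cycle types. Choose $r\in\{3,4\}$ with $r\equiv n\pmod 2$, and consider the cycle types $(a_1,\dots,a_r,1,1)$. Their number is at least a positive constant times $n^{r-1}$. Each is a rational class of $A_n$ with centraliser of order $O(n^r)$. So the values of $\Theta$ on them are integers of absolute value $O(n^{r/2})$. As $r/2<r-1$, this bounds $n$.
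\end{proof}

\begin{theorem}\label{reduction}
Under the hypotheses of this section, $d$ is bounded or $\X(G)$ is a Hamming scheme.
\end{theorem}

\begin{proof}
If $s_1=k$, use Lemmas~\ref{product} and~\ref{diagonal}. If $s_1<k$, apply Lemma~\ref{Hamming} with $a=1$ and $b=2$. The orbitals are the level sets of $\omega_1$, so they are the relations of Hamming distance.
\end{proof}

\section{Proof of the main theorems}\label{final}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{BI}]
Every scheme in the list is both $P$-polynomial and $Q$-polynomial. So it suffices to show that $\X(G)$ is in the list when $G$ is polynomial and $d$ is sufficiently large.

If the socle of $G$ is neither abelian nor simple, then $\X(G)$ is a Hamming scheme. This is Theorem~\ref{reduction} in the $Q$-case and Theorem~\ref{DT}(ii) in the $P$-case.

Let $G$ be almost simple. Proposition~\ref{prop alternating} deals with alternating socles, and Corollary~\ref{cor classical} with classical socles of dimension above an absolute constant. All other groups of Lie type have bounded rank, so Corollary~\ref{cor bounded} bounds $d$ for them. Only finitely many simple groups remain.

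Finally, let $G=X\rtimes H$ be affine. In the $P$-case, $\X(G)$ is the scheme of a cycle or is given by Theorem~\ref{DT}(iii). In the $Q$-case, consider the character group $\widehat X$ and the primitive affine group $\widehat G=\widehat X\rtimes H$. The complexification of $V_i$ is spanned by an $H$-orbit $O_i\subseteq\widehat X$, which is closed under inversion. The complexification of $V_iV_j$ is spanned by $O_iO_j$. So $\X(G)$ is $Q$-polynomial if and only if $\X(\widehat G)$ is $P$-polynomial, and the same holds with $G$ and $\widehat G$ exchanged.

By the $P$-case, $\X(\widehat G)$ is in the list, and hence it is $Q$-polynomial. Therefore $\X(G)$ is $P$-polynomial, and so it is in the list as well.
\end{proof}

\begin{remark}
We have not computed a value of $d_0$. Our methods use the group throughout, and they do not address the conjecture of Bannai and Ito for schemes which are not Schurian.
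\end{remark}

\end{document}
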